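\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem*{restateA}{Theorem 1}
\newtheorem*{restateB}{Theorem 2}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\cl}{cl}

\begin{document}

\title{Non-squeezing and waist inequalities for Hausdorff measure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{non-squeezing, waist, Hausdorff measure, exhaustive compactness}

\begin{abstract}
We show that if the complement of a closed set $K$ in the $2n$-ball of
radius $R$ embeds symplectically in the cylinder of radius $r$, then $K$ has
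two-dimensional Hausdorff measure at least $\pi(R^2-r^2)$. The proof combines
exhaustive Gromov compactness in the complement of $K$ with a new waist
inequality for limits of sweepouts. The latter also answers a question of
Gromov: every continuous map $S^d\to\R^k$, $k<d$, has a fiber whose
$(d-k)$-dimensional Hausdorff measure is at least that of $S^{d-k}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Among the first applications of pseudoholomorphic curves, in \cite{Gr85}, was
the theorem that the open ball $B^{2n}(R)$ has no symplectic embedding into
the cylinder $Z^{2n}(r)=B^2(r)\times\R^{2n-2}$ when $r<R$. One may ask how
large a closed set $K$ must be deleted from the ball before an embedding
exists. Sackel, Song, Varolgunes and Zhu \cite{SSVZ} proved that for $n=2$ the
two-dimensional lower Minkowski content of $K$ is at least $\pi(R^2-r^2)$.
They foliate the target by pseudoholomorphic spheres and apply a \emph{waist
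inequality}, that is, a statement that a family of cycles sweeping out a space
must contain a large one. Sharp waist inequalities have been obtained in two
ways.

The first is the min-max theory of Almgren \cite{Al}. It produces a minimal
variety from a family of cycles, and shows that a sufficiently regular map
$S^d\to\R^k$ has a fiber of volume at least that of the equator $S^{d-k}$.
This method measures the fibers themselves, but it needs them to form a
continuous family of rectifiable cycles.

The second is due to Gromov \cite{Gr03}; see also Memarian \cite{Me}, and see
Klartag \cite{Kl} and Akopyan and Karasev \cite{AK} for the cube and the ball.
It has three steps.
\begin{enumerate}
\item Bisect the space repeatedly into convex pieces which are nearly
  $k$-dimensional.
\item Use a Borsuk--Ulam theorem to place the centers of all pieces on one
  fiber.
\item Show that each piece has a definite part of its mass near its center.
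\end{enumerate}
This applies to every continuous map, but what it bounds is the volume of the
tubular neighborhoods of a fiber, and so its Minkowski content. That content
can be infinite even for a countable compact set. Whether the sharp inequality
holds for Hausdorff measure is a question going back to \cite{Gr03}; see
Guth's survey \cite{Gu}. The closest results we know are those of Akopyan,
Hubard and Karasev \cite{AHK}, whose Hausdorff measure bounds are in general
not sharp. In the same way, the theorem of \cite{SSVZ} leaves open whether $K$
can have Hausdorff dimension less than two.

We settle both problems, the symplectic one by following an idea of Fish and
Hofer \cite{FH},
which builds on \cite{Fi}. They allow a sequence of curves to degenerate
arbitrarily along a closed set, extract a limit on an exhaustion of its
complement by a diagonal argument, and leave all finer analysis until the
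limit is in hand. In our situation the embedding may be arbitrarily wild near
$K$. We obtain a sequence of sweepouts of the ball whose leaves are
pseudoholomorphic, with area at most $\pi r^2$, outside shrinking
neighborhoods of $K$ and of the boundary. Inside these neighborhoods a leaf
may have infinite measure, so nothing is learned by measuring it. By the
theorem of \cite{FH}, however, a limit of leaves lies in the union of $K$ and
a holomorphic curve of area at most $\pi r^2$. We therefore need a sharp waist
inequality for \emph{limits} of leaves. It yields Theorem \ref{THM_squeeze}
below, which asserts that
\[
  \HH^2(K)\geq\pi(R^2-r^2)\qquad\text{for all } n\geq2.
\]
When $n=2$, Haim-Kislev, Hind and Ostrover \cite{HHO} showed that for any
$r<R$ it is enough to delete finitely many planar disks. Hence in dimension
four the least possible Hausdorff dimension of $K$ is exactly two. We do not
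claim that the constant above is optimal, nor that dimension two can be
attained when $n\geq3$.

The waist inequality for limits, Proposition \ref{PROP_limit}, involves no
pseudoholomorphic curves, but it too is proved by taking the limit first. We
let the number of bisections in Gromov's scheme tend to infinity along the
sequence of sweepouts, and pass to a diagonal limit of the partitions. The new
observation is that in the limit, the plane of a piece is determined by its
center. After discarding a set of small measure, pieces with nearby centers
are then nearly parallel. The mass of those centered in a small set $E$ is
thus controlled by a single orthogonal projection of $E$, and the isodiametric
inequality converts this into Hausdorff measure with no loss in the constant.
Applied to the fibers of a continuous map, the argument gives Theorem
\ref{THM_waist}, the sharp Hausdorff waist inequality for the sphere, the ball
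and the cube.

\section{Preliminaries}\label{SEC_prelim}

Section \ref{SEC_shadows} introduces the quantity through which we estimate
Hausdorff measure. Section \ref{SEC_sweep} defines sweepouts and their limit
leaves. Section \ref{SEC_partitions} describes Gromov's convex partitions and
the measures which arise as limits of their pieces. The main results are
stated in Section \ref{SEC_statements}.

Throughout, $1\leq k<d$ and $m=d-k$. We write $v_l$ for the volume of the unit
$l$-ball, $\sigma_l$ for that of the unit $l$-sphere, and
\[
  \gamma_l(x)=(2\pi)^{-l/2}e^{-|x|^2/2}.
\]
The Gaussian probability measure $\gamma_d(x)\,dx$ on $\R^d$ is denoted by
$\gamma$.

\subsection{Hausdorff measure and shadows}\label{SEC_shadows}

We use the standard normalization
\[
  \HH^m(F)=\lim_{\delta\to0}\ \inf\Big\{\sum_i v_m
  \big(\tfrac12\diam E_i\big)^m : F\subset\bigcup_iE_i,\
  \diam E_i\leq\delta\Big\}.
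\]
The following is immediate from this definition.

\begin{lemma}[mass distribution]\label{LEM_mass}\hfill\\
Let $\nu$ be a finite Borel measure concentrated on a Borel set $F$, and let
$c>0$. Suppose that $\nu(E)\leq(c+o(1))\,v_m(D/2)^m$ as $D\to0$, uniformly
over compact sets $E$ of diameter at most $D$. Then $\nu(F)\leq c\,\HH^m(F)$.
\end{lemma}

\begin{definition}[shadow]\hfill\\
For a bounded set $E\subset\R^d$, let $\sh_m(E)$ be the largest volume of an
orthogonal projection of the convex hull of $E$ to an $m$-plane.
\end{definition}

\begin{lemma}[properties of shadows]\label{LEM_shadow}\hfill\\
Suppose $\diam E\leq D$. The following hold, with $C$ depending only on $m$.
\begin{enumerate}[(S1)]
\item $\sh_m(E)\leq v_m(D/2)^m$.
\item If $E'$ lies within distance $\tau\leq D$ of $E$, then
  $\sh_m(E')\leq\sh_m(E)+C\tau D^{m-1}$.
\item If $L$ is linear, then $\sh_m(LE)\leq\|\Lambda^mL\|\sh_m(E)$. Here
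  $\|\Lambda^mL\|$ is the product of the $m$ largest singular values of $L$.
\item If $I$ is a segment of length $\lambda$, then
  $\sh_{m+1}(E+I)\leq\lambda\sh_m(E)+\sh_{m+1}(E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Convex hulls and orthogonal projections do not increase diameter, so (S1) is
the isodiametric inequality in $\R^m$. Property (S2) follows from Steiner's
formula. For (S3), note that $L$ followed by a projection to an $m$-plane can
be written as an orthogonal projection to some $m$-plane followed by a linear
map with Jacobian at most $\|\Lambda^mL\|$. Finally, adding a segment to a
convex set in $\R^{m+1}$ increases its volume by the length of the segment
times the volume of the projection along the segment. This gives (S4).
\end{proof}

\subsection{Sweepouts and limit leaves}\label{SEC_sweep}

Above dimension four, pseudoholomorphic spheres need not be the fibers of a
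map. We therefore allow more general families.

\begin{definition}[sweepout]\label{DEF_sweep}\hfill\\
A \emph{$k$-sweepout} of an open set $O\subset\R^d$ is a diagram
\[
  O\xrightarrow{\ \Phi\ }U\xleftarrow{\ h\ }X\xrightarrow{\ p\ }Y,
\]
in which $X$ and $Y$ are smooth manifolds without boundary, and
\begin{enumerate}
\item $U$ is a non-empty convex open subset of some $\R^e$, and $\Phi$ is
  continuous,
\item $\dim X=e$, and $h$ is smooth, proper, and of degree one modulo two,
\item $\dim Y=k$, and $p$ is a smooth submersion.
\end{enumerate}
Its \emph{leaves} are the sets $\Phi^{-1}\big(h(p^{-1}(y))\big)$ with
$y\in Y$.
\end{definition}

Taking $U=X=Y=\R^k$ shows that the fibers of any continuous map $O\to\R^k$ are
the leaves of a $k$-sweepout.

\begin{definition}[limit leaf]\hfill\\
Consider a sequence of $k$-sweepouts of $O$, indexed by $j\in\N$. Choose a
leaf $F_j$ of each, and an infinite set $\mathcal J\subset\N$. The resulting
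\emph{limit leaf} is the relatively closed set
\[
  F_\infty=\{x\in O:\operatorname{dist}(x,F_j)\to0
  \text{ as } j\to\infty \text{ in }\mathcal J\}.
\]
\end{definition}

Observe that replacing $\mathcal J$ by an infinite subset can only enlarge
$F_\infty$.

\subsection{Convex partitions}\label{SEC_partitions}

Consider the infinite rooted binary tree. A vertex $a$ other than the root has
a depth $|a|\geq1$, a parent $a^-$ and a sibling $a'$. Let $L_N$ be the set of
the $2^N$ vertices of depth $N$, and put
\[
  Q_N=\big\{(q_a)_{1\leq|a|\leq N}: q_a\in S^k,\ q_{a'}=-q_a\big\}
  \cong(S^k)^{2^N-1}.
\]
The automorphism group $G_N$ of the tree truncated at depth $N$ has order
$2^{2^N-1}$. It acts on $Q_N$, and on any product indexed by $L_N$, by
permuting coordinates. The action on $Q_N$ is free, since a moved vertex of
least depth is sent to its sibling.

\begin{lemma}[a Borsuk--Ulam theorem]\label{LEM_BU}\hfill\\
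Let $U,X,Y,h,p$ be as in Definition \ref{DEF_sweep}, and let
$c=(c_w):Q_N\to U^{L_N}$ be continuous and $G_N$-equivariant. Then there are
$q\in Q_N$ and $y\in Y$ such that $c_w(q)\in h(p^{-1}(y))$ for all $w\in L_N$.
\end{lemma}

For maps to $\R^k$ this is the lemma used in \cite{Gr03,Me}, and Karasev and
Volovikov \cite{KV} treat maps to manifolds. We prove the present form in
Appendix \ref{SEC_BU}.

Fix a periodic sequence $V_1,V_2,\ldots$ which runs through all
$(k+1)$-dimensional coordinate subspaces of $\R^d$, and regard $q_a$ as a unit
vector in $V_{|a|}$. Starting with $\R^d$ at the root, define open convex sets
\[
  P_a(q)=P_{a^-}(q)\cap\{\ell_a>0\},\qquad
  \ell_a(x)=\langle x,q_a\rangle-t_a,
\]
where $t_a$ is the unique number for which $\gamma(P_a(q))=2^{-|a|}$. Then
$\ell_{a'}=-\ell_a$, so the sets of a given depth partition $\R^d$ up to
finitely many hyperplanes. Let $\mu_a(q)$ be the normalized restriction of
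$\gamma$ to $P_a(q)$, and let $b_a(q)$ be its barycenter. By induction on the
depth, $t_a$ is continuous in $q$, and so is the indicator function of
$P_a(q)$ as an element of $L^1(\gamma)$. Hence
$q\mapsto(b_w(q))_{w\in L_N}$ is continuous. It is also equivariant.

\begin{definition}[strongly log-concave measures]\hfill\\
Let $\mathcal S$ be the space of probability measures on $\R^d$ of the form
\[
  \mu=e^{\psi(x)-|x|^2/2}\,\HH^l|_A,
\]
where $A$ is an affine subspace of some dimension $l=\dim\mu\geq0$ and
$\psi:A\to[-\infty,\infty)$ is concave. We give $\mathcal S$ the weak
topology, and write $b(\mu)$ for the barycenter of $\mu$.
\end{definition}

Each $\mu_a(q)$ belongs to $\mathcal S$. The use of Jensen's inequality in the
next proof is familiar from the study of sections through the centroid;
compare \cite{Fr}.

\begin{lemma}[mass near the barycenter]\label{LEM_logconcave}\hfill\\
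The space $\mathcal S$ is closed among probability measures, and $b$ is
continuous on it. If $\mu\in\mathcal S$ has dimension $l$, then
\[
  \lim_{t\to0}\frac{\mu\big(B(b(\mu),t)\big)}{v_lt^l}\geq(2\pi)^{-l/2}.
\]
\end{lemma}

\begin{proof}
By Borell \cite{Bo}, the probability measures having a log-concave density on
some affine subspace form a weakly closed class. Suppose $\mu_i\to\mu$ with
$\mu_i\in\mathcal S$. Apply this to the normalized restrictions of
$e^{|x|^2/2}\mu_i$ to a large ball whose boundary is $\mu$-null, and let the
ball grow. It follows that $\mu\in\mathcal S$. The Brascamp--Lieb inequality
\cite{BL} gives $\int|x-b(\mu_i)|^2d\mu_i\leq d$. Together with tightness this
bounds the second moments of the $\mu_i$, and so $b(\mu_i)\to b(\mu)$.

The last assertion is trivial for $l=0$. Otherwise put $b=b(\mu)$ and write
the density of $\mu$ as $e^{\chi(x)-|x-b|^2/2}$, with $\chi$ concave. The
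point $b$ lies in the relative interior of the support, where $\chi$ is
continuous, so the limit equals $e^{\chi(b)}$. Since $e^{-\chi}$ is convex,
\[
  e^{-\chi(b)}\leq\int e^{-\chi}\,d\mu
  \leq\int_Ae^{-|x-b|^2/2}\,d\HH^l=(2\pi)^{l/2}.\qedhere
\]
\end{proof}

\subsection{The main results}\label{SEC_statements}

\begin{theorem}[non-squeezing for Hausdorff measure]\label{THM_squeeze}
\hfill\\
Let $n\geq2$, and let $K$ be a relatively closed subset of $B^{2n}(R)$. If
$B^{2n}(R)\setminus K$ embeds symplectically in $Z^{2n}(r)$, then
$\HH^2(K)\geq\pi(R^2-r^2)$.
\end{theorem}

\begin{theorem}[waists for Hausdorff measure]\label{THM_waist}\hfill\\
Let $1\leq k<d$ and $m=d-k$. Let $(\Sigma,w)$ be one of the pairs
\[
  (S^d,\sigma_m),\qquad(B^d(1),v_m),\qquad((0,1)^d,1).
\]
Then every continuous map $f:\Sigma\to\R^k$ has a fiber with
$\HH^m(f^{-1}(y))\geq w$.
\end{theorem}

Coordinate projections show that the three constants in Theorem
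\ref{THM_waist} are optimal.

\section{Proof of the Hausdorff measure inequalities}

We first record the two results on pseudoholomorphic curves which we need. We
then prove the waist inequality for limit leaves, and deduce the main theorems
from it.

\begin{theorem}[Gromov's spheres]\label{THM_spheres}\hfill\\
Let $M=S^2\times T^{2n-2}$ carry the product of an area form and a standard
constant symplectic form. For a $C^\infty$-dense set of compatible almost
complex structures $J$, the unparametrized $J$-holomorphic spheres in the
class $[S^2\times\mathrm{pt}]$ form a closed manifold $Y$ of dimension $2n-2$.
The spheres with one marked point form a smooth $S^2$-bundle $\widehat X\to Y$,
and the evaluation map $\mathrm{ev}:\widehat X\to M$ has degree one modulo two.
\end{theorem}

\begin{proof}
See \cite{Gr85} and \cite[Section 9.3]{MS}.
\end{proof}

\begin{theorem}[exhaustive compactness]\label{THM_FH}\hfill\\
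Let $(W,J,g)$ be an almost Hermitian manifold. Suppose $W=\bigcup_jW_j$, where
the $W_j$ are open and each $\cl(W_j)\subset W_{j+1}$ is a compact manifold
with smooth boundary. Let $(J_j,g_j)$ be almost Hermitian structures on $W_j$
converging to $(J,g)$ in $C^\infty_{\rm loc}$. Let $u_j:S_j\to W_j$ be proper
$J_j$-holomorphic curves without boundary or constant components, of genus
zero and area at most $a$. Then there are a subsequence and a proper, possibly
nodal or empty, $J$-holomorphic curve $u:S\to W$ such that
\begin{enumerate}
\item $u$ has area at most $a$,
\item if $x_j\in u_j(S_j)$ and $x_j\to x\in W$ along the subsequence, then
  $x\in u(S)$.
\end{enumerate}
\end{theorem}

\begin{proof}
By \cite[Theorem 1]{FH}, a subsequence converges to some $u$ in the exhaustive
Gromov sense. Thus for each $\ell$, the restrictions of the $u_j$ to compact
surfaces containing $u_j^{-1}(W_\ell)$ converge after reparametrization to the
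restriction of $u$ to a compact surface, and the latter surfaces exhaust $S$.
The convergence is smooth away from the nodes, which gives (1), and uniform,
which gives (2).
\end{proof}

The next statement is the main step.

\begin{proposition}[a measure on a limit leaf]\label{PROP_limit}\hfill\\
Every sequence of $k$-sweepouts of $\R^d$ has a limit leaf $F_\infty$ with the
following property. For each $\eta\in(0,1)$ there is a finite measure $\nu$ of
mass at least $1-\eta$, supported in a compact subset of $F_\infty$, such that
\begin{equation}\label{EQ_main}
  \nu(E)\leq\gamma_m(x)\sh_m(E)+o(D^m)\qquad\text{as } D\to0,
\end{equation}
uniformly over compact sets $E$ of diameter at most $D$ and points $x\in E$.
\end{proposition}

An example shows what has to be overcome. Take $d=3$ and $k=1$. Cut space into
thin horizontal layers, and cut each layer into parallel needles whose
direction changes from one layer to the next. The needles meeting a small set
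$E$ then see different layers of $E$ from different directions, and their mass
is not given by any one projection of $E$. In the limit, however, the
direction is a measurable function of the height. It is therefore continuous
off a set of small measure, and there one projection suffices. Steps 2 and 3
below establish the corresponding fact in general.

\begin{proof}
\emph{Step 1: the diagonal limit.}
Let $\Phi_j$ be the first map of the $j$-th sweepout, and apply Lemma
\ref{LEM_BU} with $N=j$ and $c_w=\Phi_j\circ b_w$. We obtain $q^j\in Q_j$ and
a leaf $F_j$ containing $b_w(q^j)$ for all $w\in L_j$. Define a probability
measure on the Polish space $\mathcal S$ by
\[
  \Pi_j=2^{-j}\sum_{w\in L_j}\delta_{\mu_w(q^j)}.
\]
Since $\int\mu\,d\Pi_j(\mu)=\gamma$ for all $j$, the sequence $\Pi_j$ is
tight. Choose an infinite set $\mathcal J$ along which $\Pi_j$ converges
weakly to some $\Pi$, and $q^j_a$ converges to some $q_a$ for every vertex
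$a$. Let $F_\infty$ be the resulting limit leaf. We have
\begin{equation}\label{EQ_average}
  \int\mu(T)\,d\Pi(\mu)=\gamma(T)
  \qquad\text{for all Borel sets } T\subset\R^d,
\end{equation}
because the two sides define measures which agree on bounded continuous
functions. Every point of $\operatorname{supp}\Pi$ is a limit along
$\mathcal J$ of points of $\operatorname{supp}\Pi_j$. As $b$ is continuous,
\begin{equation}\label{EQ_centers}
  b(\operatorname{supp}\Pi)\subset F_\infty.
\end{equation}
From now on $P_a$, $\ell_a$ and $b_a$ refer to the infinite system of
partitions given by the limit vectors $q_a$. Let $\Omega$ be the set of points
$x$ which lie, for every $i$, in a piece $P_{a_i(x)}$ of depth $i$. Then
$\gamma(\Omega)=1$.

\medskip
\emph{Step 2: almost every $\mu$ follows the branch of its barycenter.}
Fix a vertex $a$, and put $\theta(\mu)=\mu(P_a)(1-\mu(P_a))$. For $j\geq|a|$,
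each $\mu\in\operatorname{supp}\Pi_j$ gives $P_a(q^j)$ mass zero or one. Hence
\[
  \int\theta\,d\Pi_j\leq\gamma\big(P_a\,\triangle\,P_a(q^j)\big)\to0.
\]
By \eqref{EQ_average}, $\Pi$-almost every $\mu$ satisfies
$\mu(\partial P_a)=0$, and $\theta$ is continuous at each such $\mu$.
Therefore $\int\theta\,d\Pi=0$. Also $\mu(\Omega)=1$ for almost every $\mu$.
It follows that almost every $\mu$ is concentrated, at each depth, on a single
piece $P_a$. This piece is open and convex, so it contains $b(\mu)$. In
summary, for $\Pi$-almost every $\mu$,
\begin{equation}\label{EQ_branch}
  b(\mu)\in\Omega,\qquad\text{and}\qquad a_i(x)=a_i(b(\mu))\
  \text{ for all $i$ and $\mu$-almost all $x$.}
\end{equation}

\medskip
\emph{Step 3: a branch determines a plane.}
The functions $\beta_i(x)=b_{a_i(x)}$ are the conditional expectations of $x$
with respect to the successive partitions. They form a martingale bounded in
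$L^2(\gamma)$, so $\|\beta_i-\beta_{i-1}\|_{L^1(\gamma)}\to0$. Since
$b_{a^-}=\frac12(b_a+b_{a'})$, the Gaussian mean of $|\ell_a|$ over $P_{a^-}$
is
\[
  \tfrac12\big(\ell_a(b_a)-\ell_a(b_{a'})\big)
  =\langle b_a-b_{a^-},q_a\rangle\leq|b_a-b_{a^-}|.
\]
Averaging over the vertices of depth $i$ gives
\[
  \epsilon_i:=\int|\ell_{a_i(x)}(x)|\,d\gamma(x)
  \leq\|\beta_i-\beta_{i-1}\|_{L^1(\gamma)}\to0.
\]
Choose $\mathcal I\subset\N$ such that $\sum_{i\in\mathcal I}\epsilon_i<\infty$
and each $(k+1)$-dimensional coordinate subspace equals $V_i$ for infinitely
many $i\in\mathcal I$. For $x\in\Omega$ define
\[
  A(x)=\{z\in\R^d:\ell_{a_i(x)}(z)\to0\text{ as } i\to\infty
  \text{ in }\mathcal I\}.
\]
This set is empty or an affine subspace, and it depends only on the branch
$(a_i(x))_i$. By the choice of $\mathcal I$, we have $x\in A(x)$ for
$\gamma$-almost every $x$.

We claim that $\dim A(x)\leq k$. Otherwise the space of vectors parallel to
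$A(x)$ projects onto some $(k+1)$-dimensional coordinate subspace $V$. Every
such vector $v$ satisfies $\langle v,q_{a_i(x)}\rangle\to0$. The unit vectors
$q_{a_i(x)}\in V$ with $i\in\mathcal I$ and $V_i=V$ would then tend to zero,
which is absurd.

By \eqref{EQ_average}, for $\Pi$-almost every $\mu$ we have $x\in A(x)$ for
$\mu$-almost every $x$. Combining this with \eqref{EQ_branch}, we find that
for $\Pi$-almost every $\mu$,
\begin{equation}\label{EQ_plane}
  b(\mu)\in\Omega\qquad\text{and}\qquad\mu\big(A(b(\mu))\big)=1.
\end{equation}
In particular $\dim\mu\leq k$. If $\dim\mu=k$, then the affine hull of the
support of $\mu$ equals $A(b(\mu))$, and so is determined by $b(\mu)$.

\medskip
\emph{Step 4: the measure $\nu$.}
When $\dim\mu=k$, let $H(\mu)$ be the linear $k$-plane parallel to the support
of $\mu$. It is the range of the covariance matrix of $\mu$, and hence a Borel
function of $\mu$. By Lemma \ref{LEM_logconcave} and the theorems of Egorov
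and Lusin, there are compact sets $\KK_0,\KK_1\subset\operatorname{supp}\Pi$
with $\Pi(\KK_0\cup\KK_1)\geq1-\eta$, on which \eqref{EQ_plane} holds, and
such that:
\begin{enumerate}[(i)]
\item On $\KK_0$ we have $\dim\mu<k$, and $t^{-k}\mu(B(b(\mu),t))\to\infty$
  uniformly as $t\to0$.
\item On $\KK_1$ we have $\dim\mu=k$, the map $H$ is continuous, and uniformly
  as $t\to0$,
  \[
    \mu\big(B(b(\mu),t)\big)\geq(1-o(1))\,(2\pi)^{-k/2}\,v_kt^k.
  \]
\end{enumerate}
Put $\nu_i=b_*(\Pi|_{\KK_i})$ and $\nu=\nu_0+\nu_1$. By \eqref{EQ_centers},
$\nu$ is supported in a compact subset of $F_\infty$.

By Step 3, $H$ is constant on the fibers of $b|_{\KK_1}$. Since $\KK_1$ is
compact, $H$ descends to a continuous function on the compact set $b(\KK_1)$,
which we again call $H$. Let $\alpha$ be its modulus of continuity, where
planes are compared by the operator norm of the difference of their orthogonal
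projections.

\medskip
\emph{Step 5: the estimate.}
Let $E$ be compact with diameter at most $D$, and let $x\in E$. If
$b(\mu)\in E$, then $B(b(\mu),D)\subset B(x,2D)$. So \eqref{EQ_average} gives
\[
  \nu_0(E)\inf_{\mu\in\KK_0}\mu\big(B(b(\mu),D)\big)
  \leq\gamma(B(x,2D))\leq v_d(2D)^d.
\]
By (i), $\nu_0(E)=o(D^m)$.

To estimate $\nu_1(E)$, we may assume that $E$ contains a point
$x_0\in b(\KK_1)$. Put $H_0=H(x_0)$. Fix a large number $\lambda$, let
$t=\lambda D$, and take $D$ so small that $\lambda\alpha(D)\leq1$. Let $T$ be
the set of $z\in\R^d$ such that $|z-x|\leq t+D$ and the projection of $z$ to
$H_0^\perp$ lies within $\alpha(D)t$ of the projection of $E$.

Suppose $\mu\in\KK_1$ and $b(\mu)\in E$. Every point of
$\operatorname{supp}\mu\cap B(b(\mu),t)$ has the form $b(\mu)+v$ with
$v\in H(\mu)$ and $|v|\leq t$. The projection of $v$ to $H_0^\perp$ has length
at most $\alpha(D)t$, so this point lies in $T$. Hence \eqref{EQ_average} and
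(ii) give
\[
  (1-o(1))\,(2\pi)^{-k/2}\,v_kt^k\,\nu_1(E)\leq\gamma(T).
\]
On the other hand, $T$ lies in the product of a ball of radius $t+D$ in $H_0$
with the closed $\alpha(D)t$-neighborhood of the projection of $E$ in the
$m$-plane $H_0^\perp$. By (S2) and the uniform continuity of $\gamma_d$,
\[
  \gamma(T)\leq\big(\gamma_d(x)+o(1)\big)\,v_k(t+D)^k\,
  \big(\sh_m(E)+C\lambda\alpha(D)D^m\big).
\]
Now $(2\pi)^{k/2}\gamma_d=\gamma_m$, and $\sh_m(E)=O(D^m)$ by (S1). For fixed
$\lambda$ we conclude that
\[
  \nu_1(E)\leq(1+\lambda^{-1})^k\,\gamma_m(x)\sh_m(E)+o(D^m),
\]
uniformly in $E$ and $x$. Since $\lambda$ is arbitrary, \eqref{EQ_main}
follows.
\end{proof}

We pass from Gaussian space to other domains by a change of variables, as
Klartag did for the cube in \cite{Kl}.

\begin{corollary}[waists of limit leaves]\label{COR_limit}\hfill\\
Let $(O,w)$ be either $(B^d(R),v_mR^m)$ or $((0,1)^d,1)$. Then every sequence
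of $k$-sweepouts of $O$ has a limit leaf with $\HH^m(F_\infty)\geq w$.
\end{corollary}

\begin{proof}
By scaling we may take $R=1$. We first find a diffeomorphism $\Psi:O\to\R^d$
such that
\begin{equation}\label{EQ_jacobian}
  \gamma_m(\Psi(z))\,\|\Lambda^md\Psi(z)\|\leq1/w
  \qquad\text{for all } z\in O.
\end{equation}
For the cube, apply the inverse of the standard normal distribution function
in each coordinate. With $x=\Psi(z)$, the matrix $d\Psi(z)$ is diagonal with
entries $\sqrt{2\pi}\,e^{x_i^2/2}$, and \eqref{EQ_jacobian} follows.

For the ball, define $s:[0,\infty)\to[0,1)$ by
$s(\rho)^m=\int_{B^m(\rho)}\gamma_m$, and let
$\Psi(s(\rho)\theta)=\rho\theta$ for unit vectors $\theta$. The ratio
$s(\rho)/\rho$ is a smooth positive function of $\rho^2$, and $s'>0$, so
$\Psi$ is a diffeomorphism. This ratio is also decreasing, since its $m$-th
power is proportional to the mean of $\gamma_m$ over $B^m(\rho)$. Thus the
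radial singular value $1/s'$ of $d\Psi$ is at least the tangential one,
$\rho/s$. Differentiating the definition of $s$ gives
\[
  \|\Lambda^md\Psi\|=\frac{\rho^{m-1}}{s^{m-1}s'}
  =\frac1{v_m\gamma_m(\rho)},
\]
which is \eqref{EQ_jacobian}.

Transport the sweepouts to $\R^d$ by $\Psi$, apply Proposition
\ref{PROP_limit}, and transport the result back. We obtain a limit leaf
$F_\infty\subset O$ and, for each $\eta$, a measure $\nu'=(\Psi^{-1})_*\nu$ of
mass at least $1-\eta$ with compact support in $F_\infty$. Let $E$ be a
compact set of diameter at most $D$ containing a point $z$ of this support. As
$D\to0$, the set $\Psi(E)$ has diameter $O(D)$ and lies within $o(D)$ of a
translate of $d\Psi(z)E$, uniformly in $E$ and $z$. By \eqref{EQ_main},
(S1)--(S3) and \eqref{EQ_jacobian},
\[
  \nu'(E)\leq w^{-1}v_m(D/2)^m+o(D^m).
\]
Lemma \ref{LEM_mass} gives $\HH^m(F_\infty)\geq(1-\eta)w$, and $\eta$ is
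arbitrary.
\end{proof}

We can now prove the main theorems, and we repeat each before its proof.

\begin{restateA}[non-squeezing for Hausdorff measure]\hfill\\
Let $n\geq2$, and let $K$ be a relatively closed subset of $B^{2n}(R)$. If
$B^{2n}(R)\setminus K$ embeds symplectically in $Z^{2n}(r)$, then
$\HH^2(K)\geq\pi(R^2-r^2)$.
\end{restateA}

\begin{proof}
Write $O=B^{2n}(R)$ and $W=O\setminus K$, and let $\varphi:W\to Z^{2n}(r)$ be
the embedding. We may assume $W\neq\emptyset$. Let $\omega_0$ and $J_0$ be the
standard structures on $W$, and choose an exhaustion $W=\bigcup_jW_j$ as in
Theorem \ref{THM_FH}.

Fix $j$. For $\rho_j$ large, the compact set $\varphi(\cl(W_{j+1}))$ lies in
the convex open set
\[
  U_j=B^2(r)\times(-\rho_j,\rho_j)^{2n-2}.
\]
Regard $U_j$ symplectically as an open subset of $M_j=S^2\times T^{2n-2}$,
where the sphere has area $\pi r^2$. Choose a compatible almost complex
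structure on $M_j$ which equals $\varphi_*J_0$ near $\varphi(\cl(W_j))$.
Perturb it to a structure $\widehat J_j$ to which Theorem \ref{THM_spheres}
applies, so slightly that $J_j=\varphi^*\widehat J_j$ is within $1/j$ of $J_0$
in $C^j(\cl(W_j))$. Put $g_j=\omega_0(\cdot,J_j\cdot)$.

Since $U_j$ is convex, $\varphi|_{\cl(W_j)}$ extends to a continuous map
$\Phi_j:O\to U_j$. Let $Y_j$ be the space of spheres from Theorem
\ref{THM_spheres}. Then
\[
  O\xrightarrow{\ \Phi_j\ }U_j\xleftarrow{\ \mathrm{ev}\ }
  \mathrm{ev}^{-1}(U_j)\longrightarrow Y_j
\]
is a $(2n-2)$-sweepout of $O$. Its leaves are the preimages under $\Phi_j$ of
$\widehat J_j$-holomorphic spheres of area $\pi r^2$.

By Corollary \ref{COR_limit}, there are such spheres
$\hat u_j:S^2\to M_j$ and a subsequence for which the leaves
$F_j=\Phi_j^{-1}(\hat u_j(S^2))$ have a limit leaf with
\[
  \HH^2(F_\infty)\geq\pi R^2.
\]
Put $S_j=\hat u_j^{-1}(\varphi(W_j))$ and
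$u_j=\varphi^{-1}\circ\hat u_j:S_j\to W_j$. This is a proper $J_j$-holomorphic
curve without boundary, of genus zero and $g_j$-area at most $\pi r^2$. By
unique continuation it has no constant component. Since $\Phi_j=\varphi$ on
$W_j$, we have $F_j\cap W_j=u_j(S_j)$.

Theorem \ref{THM_FH} provides a further subsequence and a $J_0$-holomorphic
curve $u:S\to W$ of Euclidean area at most $\pi r^2$. Let
$x\in F_\infty\cap W$. Then $x$ is a limit of points $x_j\in F_j$. For large
$j$ these lie in $W_j$, and hence in $u_j(S_j)$, so $x\in u(S)$. We have shown
that $F_\infty\subset K\cup u(S)$. By the area formula,
\[
  \pi R^2\leq\HH^2(F_\infty)\leq\HH^2(K)+\HH^2(u(S))
  \leq\HH^2(K)+\pi r^2.\qedhere
\]
\end{proof}

\begin{restateB}[waists for Hausdorff measure]\hfill\\
Let $1\leq k<d$ and $m=d-k$. Let $(\Sigma,w)$ be one of the pairs
$(S^d,\sigma_m)$, $(B^d(1),v_m)$, $((0,1)^d,1)$. Then every continuous map
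$f:\Sigma\to\R^k$ has a fiber with $\HH^m(f^{-1}(y))\geq w$.
\end{restateB}

\begin{proof}
For the ball and the cube, apply Corollary \ref{COR_limit} to the constant
sequence of sweepouts given by the fibers of $f$, and write
$F_j=f^{-1}(y_j)$. If $x\in F_\infty$, then $y_j\to f(x)$ along $\mathcal J$.
Hence $F_\infty$ lies in a single fiber, which therefore has measure at least
$w$.

For the sphere, define continuous maps $f_j:\R^{d+1}\to\R^k$ by $f_j(0)=0$ and
\[
  f_j(x)=\min(1,j|x|)\,f(x/|x|).
\]
Apply Proposition \ref{PROP_limit} to their fibers, with $d+1$ and $m+1$ in
place of $d$ and $m$. As above, $f(x/|x|)$ is constant on
$F_\infty\setminus\{0\}$. This set therefore lies in the cone over a single
fiber $F$ of $f$. Fix $\eta$, let $\nu$ be the corresponding measure, and
choose $\rho$ with $\operatorname{supp}\nu\subset B(0,\rho)$. By
\eqref{EQ_main}, $\nu(\{0\})=0$. Radial projection thus sends $\nu$ to a
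measure $\bar\nu$ on $F$ of mass at least $1-\eta$.

We use Euclidean diameters on $S^d$, which does not affect $\HH^m$. Let
$E\subset S^d$ be compact with diameter at most $D$, and let $\theta\in E$.
Fix a large number $\lambda$, put $\rho_i=i\lambda D$, and cut the cone over
$E$ into the pieces
\[
  E_i=\{s\theta':\theta'\in E,\ \rho_i\leq s\leq\rho_{i+1}\},
  \qquad 0\leq i\leq\rho/(\lambda D).
\]
Each $E_i$ has diameter $O(D)$ and lies within $\lambda D^2$ of
$\rho_iE+[0,\lambda D]\theta$. By (S1), (S2) and (S4),
\[
  \sh_{m+1}(E_i)\leq\lambda D\,\rho_i^m\,v_m(D/2)^m
  +v_{m+1}(\rho D/2)^{m+1}+o(D^{m+1}).
\]
Apply \eqref{EQ_main} to $E_i$ at the point $\rho_i\theta$, and sum over $i$.
As $D\to0$,
\[
  \sum_i\gamma_{m+1}(\rho_i)\,\rho_i^m\,\lambda D
  \longrightarrow\int_0^\rho\gamma_{m+1}(s)\,s^m\,ds\leq\frac1{\sigma_m},
\]
because $\gamma_{m+1}$ has integral one over $\R^{m+1}$. There are at most
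$1+\rho/(\lambda D)$ pieces, so
\[
  \bar\nu(E)\leq\Big(\frac1{\sigma_m}+\frac{C}{\lambda}+o(1)\Big)
  v_m(D/2)^m,
\]
where $C$ depends only on $m$ and $\rho$. Lemma \ref{LEM_mass} gives
$1-\eta\leq(\sigma_m^{-1}+C/\lambda)\,\HH^m(F)$. Letting first
$\lambda\to\infty$ and then $\eta\to0$, we obtain $\HH^m(F)\geq\sigma_m$.
\end{proof}

\appendix

\section{The Borsuk--Ulam count}\label{SEC_BU}

We prove Lemma \ref{LEM_BU} by the usual method of counting solutions modulo
two and comparing with a model; compare \cite{Gr03,KV}.

\begin{proof}[Proof of Lemma \ref{LEM_BU}]
Write $Q$, $G$, $L$ for $Q_N$, $G_N$, $L_N$. We seek a point $(q,(x_w),y)$ of
$\mathcal M=Q\times X^L\times Y$ satisfying
\begin{equation}\label{EQ_system}
  h(x_w)=c_w(q)\qquad\text{and}\qquad p(x_w)=y
  \qquad\text{for all } w\in L.
\end{equation}
Since $h$ is proper, the solutions form a compact set. The same is true over
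any homotopy of $c$.

Let $z$ be a regular value of $h$, so that $h^{-1}(z)=\{z_1,\ldots,z_l\}$ with
$l$ odd. We may assume that the points $p(z_i)$ are distinct. Indeed, as $p$
is a submersion and $k\geq1$, this can be arranged by precomposing $p$ with
diffeomorphisms which are supported near $h^{-1}(z)$ and tend to the identity.
Solutions of the perturbed systems then accumulate on a solution of
\eqref{EQ_system}.

The group $G$ acts freely on $\mathcal M$. The system \eqref{EQ_system} says
that a section of the associated bundle over $\mathcal M/G$ with fiber
$(\R^e\times Y\times Y)^L$ meets the closed subbundle with fiber
$(\{0\}\times\Delta_Y)^L$, where $\Delta_Y$ is the diagonal. This subbundle
has codimension $2^N(e+k)=\dim\mathcal M$. Hence there is an intersection
number modulo two. It is invariant under equivariant homotopies of $c$, and it
vanishes if there are no solutions. Since $U$ is convex, it does not depend on
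$c$. It remains to find one $c$ for which it is non-zero.

Over a small ball about $z$, the map $h$ has local inverses $h_i^{-1}$ with
$h_i^{-1}(z)=z_i$, whose images make up the entire preimage of the ball. For a
small enough ball, the submersions $p_i=p\circ h_i^{-1}$ have disjoint images.
Choose a linear map $\iota:\R^k\to\R^e$ such that each $dp_i(z)\circ\iota$ is
invertible. After multiplying $\iota$ by a small constant, each map
$s\mapsto p_i(z+\iota s)$ is an open embedding of $B^k(N+1)$ in $Y$. Let
$\mathrm{pr}:S^k\to\R^k$ forget the last coordinate, and define the
equivariant map
\[
  c_w(q)=z+\iota s_w(q),\qquad s_w(q)=\sum_a\mathrm{pr}(q_a),
\]
where the sum is over the non-root vertices on the path from the root to $w$.

For this $c$, all the points $x_w$ of a solution lie in the image of the same
$h_i^{-1}$. For each $i$, the system \eqref{EQ_system} then reduces to the
equations $s_w(q)=s$, $w\in L$, in the unknowns $q\in Q$ and $s\in\R^k$.
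Consider the linear map
\[
  \big((\xi_a),s\big)\longmapsto\Big(\sum_a\xi_a-s\Big)_{w\in L},
  \qquad \xi_a\in\R^k,\quad\xi_{a'}=-\xi_a,
\]
with the sums taken along paths as above. Comparing siblings, beginning at
depth $N$, shows that it is injective. It is therefore an isomorphism, as both
spaces have dimension $2^Nk$. So the solutions are exactly those $q$ for which
every $q_a$ is a pole of $S^k$. They are transverse, because $\mathrm{pr}$ is
a local diffeomorphism at the poles. There are $2^{2^N-1}$ of them, and they
form one $G$-orbit. The intersection number is thus $l$, which is odd.
\end{proof}

\end{document}
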